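# Trapped water waves over a compactly supported seabed, and their absence in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the uniqueness problem for linear water waves over a localized uneven bottom. In three dimensions uniqueness fails: for every depth and frequency there is a smooth seabed, flat outside a compact set, that traps an exponentially decaying wave in the open sea. The construction uses shallow plateaus joined to deep water, following the reduction of Nazarov and Taskinen. In two dimensions uniqueness holds for every bottom and every frequency. The two-dimensional argument also proves the conjecture that all planar sloshing eigenvalues are simple.

## 1. The problem and the results

Let water occupy a domain $\Omega\subset\{z<0\}$ with free surface $S\subset\{z=0\}$. Waves of frequency $\omega$ are described by

$$\Delta u=0\ \text{ in }\Omega,\qquad \partial_zu=\lambda u\ \text{ on }S,\qquad \partial_nu=0\ \text{ on }\partial\Omega\setminus\overline S,\tag{1}$$

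where $\lambda=\omega^2/g$. If $\Omega$ is unbounded, a nonzero weak solution $u\in H^1(\Omega)$ is a *trapped mode*. The scattering problem has a unique solution exactly when there is no trapped mode. The uniqueness problem for an uneven bottom asks whether a local variation of the seabed alone can trap a wave.

### Previous results

**Uniqueness.** The theory begins with Kreisel [1] and John [2]. For variable depth, uniqueness was proved by Vainberg and Maz'ya [3], Fitz-Gerald and Grimshaw [4] and others; see the monograph [5]. These theorems restrict the geometry or the frequency.

**Trapping by bodies.** M. McIver [6] found modes trapped by surface-piercing bodies, and P. McIver and M. McIver [7] gave a three-dimensional example. For submerged bodies there are two-dimensional examples [8] and numerical evidence for a torus [9].

**Trapping by topography.** Waves can be guided along infinite periodic topography [10]. For a circular seamount, Longuet-Higgins [11] showed within shallow-water theory that energy always leaks. The perfectly trapping shallow-water profiles of Porter [12] need unbounded depth. To my knowledge, no trapped mode over a compactly supported seabed in the open sea was known.

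**Sloshing.** In a bounded planar container, all eigenvalues of (1) are conjectured to be simple [13, 14]. The fundamental eigenvalue is studied in [13]. Levitin, Parnovski, Polterovich and Sher [15, Corollary 1.6] proved simplicity of all but finitely many eigenvalues, under conditions at the corners. Ghimenti, Micheletti and Pistoia [16] proved generic simplicity in 2026, and record the general conjecture as open.

### New results

For a positive function $H$ on $\mathbb R^2$, put $\Omega_H=\{(y,z):y\in\mathbb R^2,\ -H(y)<z<0\}$. By scaling, we take the depth at infinity to be $1$.

**Theorem 1.** *For every $\lambda>0$ there is a positive $H\in C^\infty(\mathbb R^2)$, equal to $1$ outside a compact set, such that (1) has a nonzero exponentially decaying solution $u\in H^1(\Omega_H)$.*

Thus the Dirichlet-to-Neumann operator has an eigenvalue embedded in its continuous spectrum.

A planar *channel* is a locally Lipschitz domain bounded by the line $S=\{z=0\}$ and by a simple curve in $\{z<0\}$ that coincides with $z=-d_\pm$ for large $\pm x$. Overhangs are allowed.

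**Theorem 2.** *In a planar channel, for every $\lambda>0$, a bounded solution of (1) that tends to zero at one end vanishes identically. Hence there are no trapped modes, and no incident wave is totally reflected.*

A planar *container* is a bounded simply connected Lipschitz domain in $\{z<0\}$ whose free surface $S$ is an interval.

**Theorem 3.** *In a planar container, every eigenfunction of (1) has nonzero limits at both endpoints of $S$. Every sloshing eigenvalue is simple.*

### Method

Nazarov and Taskinen [17] open spectral gaps in a periodic canal by joining a shallow layer to deep pools. In their reduction, the shallow part obeys a two-dimensional Helmholtz equation. The deep part is an equipotential to leading order, and its next term is a singular field driven by the flux through the junction.

We apply this idea to thin flat-topped seamounts, with the ocean as the deep pool. Each top resonates like a Dirichlet membrane and acts on the ocean as a point source. Many seamounts on a circle approximate the wave-free ring source of [7].

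Infinitely many angular harmonics still radiate weakly. We cancel all of them exactly by a small corrugation of the bottom, which scatters the ring's evanescent field. The corrugation is found with a weight vanishing to infinite order, a device borrowed from Corvino's gluing method [18].

Sections 2–5 prove Theorem 1. Theorems 2 and 3 have a short, independent proof in Section 6.

## 2. The flat layer and the ring potential

All functions are real. We write $r=|y|$, and $B_\rho$ is the disc $r<\rho$. The constants $C,c>0$ depend only on $\lambda$, except in Section 3.

### Vertical modes

The form $\int_{-1}^0v'^2\,dz-\lambda v(0)^2$ on $H^1(-1,0)$ has eigenvalues $-k^2,\kappa_1^2,\kappa_2^2,\dots$, where

$$k\tanh k=\lambda,\qquad \kappa_n\tan\kappa_n=-\lambda,\qquad (n-\tfrac12)\pi<\kappa_n<n\pi .$$

The eigenfunctions are $Z=\cosh k(z+1)$ and $Z_n=\cos\kappa_n(z+1)$. Put $Pv=\int_{-1}^0vZ\,dz$. Since $\kappa_1^2>0$,

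$$\int_{-1}^0v'^2\,dz-\lambda v(0)^2\ge c\|v\|_{H^1}^2\qquad\text{if }Pv=0.\tag{2}$$

### The ring potential

Fix $a>0$ with $J_0(ka)=0$. For $r>a$, define

$$\Phi(y,z)=\frac1{2\pi}\sum_{n\ge1}\frac{Z_n(0)Z_n(z)}{\|Z_n\|_{L^2}^2}\,I_0(\kappa_na)K_0(\kappa_nr).$$

The series converges locally uniformly with all derivatives, and solves (1) in this part of the flat layer. Its first term dominates as $r\to\infty$. Since $Z_1(0)<0$ and $K_0'<0$, we can fix $R_1>a+3$, $R_2=R_1+1$ and $c_0>0$ such that

$$\partial_r\Phi(y,-1)\ge c_0\qquad\text{on }A=\{R_1<r<R_2\}.\tag{3}$$

Also fix $R>R_2+1$ with $J_m(kR)\ne0$ for all integers $m\ge0$. This excludes only countably many values of $R$.

### An auxiliary space

Let $H$ be a positive $C^3$ function equal to $1$ for $r\ge R_2$. Set

$$Q_H(u,g)=\int_{\Omega_H}\nabla u\cdot\nabla g-\lambda\int_{z=0}ug,\qquad \|u\|_H^2=\int_{\Omega_H}|\nabla u|^2+\int_{z=0}u^2,$$

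$$X_H=\{u\in H^1(\Omega_H):Pu(y)=0\text{ for }r>R\}.$$

The constraint suppresses the propagating mode outside $B_R$. We will remove it in Section 4.

The norm $\|\cdot\|_H$ is equivalent to the $H^1$ norm, uniformly over regions where $\frac12\le H\le2$. By (2),

$$Q_H(u,u)+(\lambda+1)\int_{B_R}u(y,0)^2dy\ge c\|u\|_H^2,\qquad u\in X_H.\tag{4}$$

This inequality holds on each vertical line. It therefore remains true when all integrals are restricted to $y$ in a measurable set.

We write $\tilde u(y,z)=u(y,H(y)z)$, which identifies $X_H$ with $X_1$. The bottom trace is $u_B(y)=u(y,-H(y))$.

A *corrugation of size $\delta$* is a function $\beta\in C^3(\mathbb R^2)$ supported in $\overline A$ with $\|\beta\|_{C^3}\le\delta$. It defines the depth

$$G=1+b,\qquad b=k^{-1}\operatorname{arsinh}(k\beta).$$

Let $M=\overline{B_{a+1}}\times[-1,0]$, and let $\langle g\rangle$ be the mean of $g(y,0)$ over the circle $r=a$. We call $\phi\in X_G$ an *$\eta$-ring potential* if

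$$|Q_G(\phi,g)-\langle g\rangle|\le\eta\|g\|_{C^1(M)}\quad\text{for all }g\in X_G\text{ with }g|_M\in C^1(M).\tag{5}$$

**Lemma 4.** *There is $\delta_0\in(0,1)$ such that, for every corrugation of size $\delta\le\delta_0$, we have $\frac12\le G\le2$ and the following statements hold.*

*(a) For each $F\in L^2(\Omega_1)$ there is a unique $g_F^\beta\in X_G$ with $Q_G(v,g^\beta_F)=\int_{\Omega_1}F\tilde v$ for all $v\in X_G$. For fixed $F\in C_c^\infty(\Omega_1)$, the norm $\|g_F^\beta\|_{C^1(M)}$ is bounded independently of $\beta$.*

*(b) Every $\eta$-ring potential satisfies $\|\phi_B-\Phi(\cdot,-1)\|_{C^2(\overline A)}\le C(\delta+\eta)$.*

*Proof.* (a) Write $u\in X_1$ as $\psi(y)Z(z)+u^\perp$, with $\psi\in H_0^1(B_R)$ and $Pu^\perp=0$. The two parts are $Q_1$-orthogonal. On the first, $Q_1$ is a multiple of $\int(|\nabla\psi|^2-k^2\psi^2)$, which is invertible by the choice of $R$. On the second, it is coercive by (2). So $Q_1:X_1\to X_1^*$ is an isomorphism.

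After flattening, $Q_G$ becomes $\int_{\Omega_1}\mathsf A\nabla\tilde u\cdot\nabla\tilde g-\lambda\int_{z=0}\tilde u\tilde g$. Here $\mathsf A=I$ for $y\notin A$, and $\|\mathsf A-I\|_{C^2}\le C\delta$. For small $\delta_0$, a Neumann series gives $g_F^\beta$, with

$$\|\tilde g_F^\beta\|_{H^1}\le C\|F\|_{L^2},\qquad \|\tilde g_F^\beta-g_F^0\|_{H^1}\le C\delta\|F\|_{L^2}.\tag{6}$$

Over $B_{a+2}$, the function $g_F^\beta$ solves $-\Delta g=F$ with the flat boundary conditions of (1). Local elliptic estimates finish (a).

(b) Let $F$ be supported in $\Sigma=\{R_1-1<r<R_2+1\}\times(-1,0)$. Then $F=0$ over $B_{a+2}$, so the bounds (6) also hold in $C^1(M)$. Taking $g=g_F^\beta$ in (5) gives

$$\Big|\int F\tilde\phi-\langle g_F^0\rangle\Big|\le C(\delta+\eta)\|F\|_{L^2}.$$

Expand $g_F^0=g_0Z+\sum_{n\ge1} g_nZ_n$. In $B_{a+2}$ we have $(\Delta+k^2)g_0=0$, so the mean of $g_0$ over $r=a$ is $J_0(ka)g_0(0)=0$.

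For $n\ge1$ we have $(-\Delta+\kappa_n^2)g_n=F_n$ on $\mathbb R^2$, where $F_n=\|Z_n\|^{-2}\int FZ_n\,dz$. The mean of $g_n$ over $r=a$ is therefore

$$I_0(\kappa_na)g_n(0)=\frac{I_0(\kappa_na)}{2\pi}\int K_0(\kappa_nr)F_n\,dy.$$

Summing gives $\langle g_F^0\rangle=\int F\Phi$. By duality, $\|\tilde\phi-\Phi\|_{L^2(\Sigma)}\le C(\delta+\eta)$.

By (5), $Q_G(\phi,g)=0$ whenever $g$ vanishes on $M$. So in $\Sigma$ the difference $\tilde\phi-\Phi$ solves the flattened boundary value problem with divergence-form data $(I-\mathsf A)\nabla\Phi$. These data are $O(\delta)$ in $C^2$. Local Schauder estimates give (b). ∎

## 3. Shallow plateaus in deep water

Let $\mu_1<\mu_2$ be the first two distinct Dirichlet eigenvalues of the unit disc. We have $\mu_1\approx5.78$ and $\mu_2\approx14.68$, so $\mu_2>2\mu_1$. Let $e_1$ be the positive first eigenfunction, normalized in $L^2$. Put

$$T=\Big[\frac{\lambda}{2\mu_1},\frac{3\lambda}{2\mu_1}\Big].$$

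Then $t\mu_2>\lambda$ for all $t\in T$.

Let $y_1,\dots,y_N$ be equally spaced points on the circle $r=a$. *Symmetric* will mean invariant under rotation by $2\pi/N$. In this section, constants may depend on $N$.

Fix a smooth $\sigma:\mathbb R\to[0,1]$ with $\sigma=1$ on $(-\infty,-1]$ and $\sigma=0$ on $[0,\infty)$. For small $\varepsilon>0$, $t\in T$, and a symmetric corrugation of size $\delta_0$, define

$$H(y)=G(y)-(1-h)\sum_{j=1}^N\sigma\Big(\frac{|y-y_j|-\varepsilon}{\varepsilon^2}\Big),\qquad h=t\varepsilon^2.\tag{7}$$

Let $D$ be the union of the discs $D_j=\{|y-y_j|<\varepsilon\}$. Then $h\le H\le G$, with $H=G$ outside $D$ and $H=h$ for $|y-y_j|\le\varepsilon-\varepsilon^2$. The water above $D$ has volume $O(\varepsilon^3)$.

### Extension through the seamounts

Take a rotation-equivariant extension operator from $B_2\setminus\overline{B_1}$ to $B_2$ that preserves constants and is bounded on both $L^2$ and $H^1$. For example, subtract the mean, reflect, cut off, and add the mean back. By Poincaré's inequality, it is also bounded for the gradient seminorm.

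Apply it at scale $\varepsilon$ around each $y_j$, separately for each $z$. This gives a linear map $E:X_H\to X_G$ with $Eu=u$ for $y\notin D$ and

$$\|Eu\|_{H^1(\Omega_G)}\le C\|u\|_{H^1(\Omega_H\cap\{y\notin D\})},\tag{8}$$

uniformly in $\varepsilon$.

### The forced problem

Define

$$\ell(g)=\sum_j\int_{D_j}g(y,0)\,\varepsilon^{-1}e_1\Big(\frac{y-y_j}\varepsilon\Big)dy.$$

We seek a symmetric $u\in X_H$ and a number $\tau$ such that

$$Q_H(u,g)=\tau\ell(g)\qquad\text{for all }g\in X_H.\tag{9}$$

By averaging over rotations, it suffices to use symmetric $g$.

Let $g\in X_G$ be $C^1$ on $M$. The expressions $Q_G(Eu,g)$ and $Q_H(u,g)$ differ only over $D$. The cylinder $D\times(-1,0)$ and its top have measure $O(\varepsilon^2)$, and the water in it has volume $O(\varepsilon^3)$. So (9), Cauchy–Schwarz and the trace inequality give

$$\Big|Q_G(Eu,g)-\tau\ell(g)-\lambda\int_D(ug)(y,0)\,dy\Big|\le C\big(\varepsilon\|Eu\|_{H^1}+\varepsilon^{3/2}\|u\|_H\big)\|g\|_{C^1(M)}.\tag{10}$$

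**Lemma 5.** *Fix $N$. Consider a sequence of symmetric solutions of (9) with $\varepsilon\to0$, $t\to t_*$, arbitrary symmetric corrugations of size $\delta_0$, and $\|u\|_H+|\tau|$ bounded. Suppose that $\ell(u)\to N\gamma$. Then:*

*(i) $\varepsilon u(y_1+\varepsilon\,\cdot\,,0)\to\gamma e_1$ in $L^2(B_1)$, and $\tau\to\gamma(t_*\mu_1-\lambda)$;*

*(ii) $\|Eu\|_{H^1}\to0$;*

*(iii) if $\gamma=0$, then $\|u\|_H\to0$.*

*Proof.* It suffices to prove the assertions along a subsequence of any given subsequence. So we may assume $\tau\to\tau_*$.

*The deep part.* By (8), $\widetilde{Eu}$ is bounded in $H^1(\Omega_1)$. By (10), $|Q_G(Eu,g)|\le C\varepsilon\|g\|_{C^1(M)}$. Taking $g=g_F^\beta$ with $F\in C_c^\infty(\Omega_1)$ shows that $\widetilde{Eu}\rightharpoonup0$. Compactness of the trace gives

$$\int_{B_R\setminus D}u(y,0)^2dy\to0.\tag{11}$$

*The shallow part.* On $B_2\times(-1,0)$, put $V(\xi,s)=\varepsilon u(y_1+\varepsilon\xi,hs)$. A change of variables gives

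$$\int\big(t|\nabla_\xi V|^2+h^{-1}|\partial_sV|^2\big)+\int_{B_2}V(\xi,0)^2d\xi\le\|u\|_H^2.$$

Along a subsequence, $V$ converges weakly in $H^1$ to a function $v(\xi)$ independent of $s$. Also $V(\cdot,0)\to v$ in $L^2(B_2)$.

By Hölder's inequality and the trace embedding of $H^1$ into $L^4$,

$$\|V(\cdot,0)\|_{L^2(B_2\setminus B_1)}\le C\varepsilon^{1/2}\|Eu(\cdot,0)\|_{L^4(B_R)}\to0.$$

Thus $v$ vanishes on the annulus, and so $v\in H_0^1(B_1)$.

Test (9) with $g=\varepsilon^{-1}\psi((y-y_1)/\varepsilon)$, where $\psi\in C_c^\infty(B_1)$. For small $\varepsilon$ this function is supported where $H=h$. In the limit we obtain

$$-t_*\Delta v-\lambda v=\tau_*e_1\quad\text{in }B_1.$$

Since $t_*\mu_2>\lambda$, the function $v$ is a multiple of $e_1$. By symmetry, $\int ve_1=\lim\ell(u)/N=\gamma$. This proves (i).

*The energy.* Split $Q_H(u,u)=Q^{\rm in}+Q^{\rm out}$ into the parts with $y\in D$ and $y\notin D$. By weak lower semicontinuity,

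$$\liminf Q^{\rm in}\ge N\int_{B_1}(t_*|\nabla v|^2-\lambda v^2)=N\gamma\tau_*=\lim\tau\ell(u)=\lim Q_H(u,u).$$

Hence $\limsup Q^{\rm out}\le0$. Now (4), restricted to $y\notin D$, together with (11) and (8) gives (ii).

If $\gamma=0$, then $Q_H(u,u)\to0$. Also $\int_{B_R}u(y,0)^2dy\to0$ by (i) and (11). So (4) gives (iii). ∎

**Proposition 6.** *Let $\eta>0$ and $N\ge4\pi a/\eta$. For all sufficiently small $\varepsilon$, the following holds for every $t\in T$ and every symmetric corrugation of size $\delta_0$.*

*Problem (9) has a unique symmetric solution $(u,\tau)$ with $\ell(u)=N$. It satisfies*

$$|\tau-(t\mu_1-\lambda)|\le\lambda/2,\tag{12}$$

*and*

$$\phi=\frac{Eu}{N\varepsilon t\mu_1\int_{B_1}e_1}$$

*is an $\eta$-ring potential. For fixed $\varepsilon$, the map $(t,\beta)\mapsto(\tau,\tilde\phi)$ is continuous from $T\times C^3$ to $\mathbb R\times H^1(\Omega_1)$.*

*Proof.* For small $\varepsilon$, all symmetric solutions of (9) satisfy

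$$\|u\|_H+|\tau|\le C|\ell(u)|.$$

Otherwise there would be a sequence with $\varepsilon\to0$, $\|u\|_H+|\tau|=1$ and $\ell(u)\to0$. This contradicts Lemma 5 with $\gamma=0$.

By (4), the form $Q_H(u,g)-\tau\ell(g)-\tau'\ell(u)$ on pairs $(u,\tau)$, $(g,\tau')$ is coercive up to a compact perturbation. It is therefore Fredholm of index zero on the symmetric subspace. The estimate shows that it is injective there, so the normalized problem is uniquely solvable.

After flattening, this form depends continuously on $(t,\beta)$ in operator norm. This proves the continuity statement.

Now apply Lemma 5 with $\gamma=1$. Since it applies to arbitrary sequences of parameters, its conclusions are uniform in $(t,\beta)$. Part (i) gives (12). Inserting (i) and (ii) in (10) gives

$$Q_G(Eu,g)=\varepsilon t\mu_1\Big(\int e_1\Big)\sum_jg(y_j,0)+o(\varepsilon)\|g\|_{C^1(M)}.$$

Finally,

$$\Big|\frac1N\sum_jg(y_j,0)-\langle g\rangle\Big|\le\frac{2\pi a}N\|g\|_{C^1(M)}\le\frac\eta2\|g\|_{C^1(M)}.$$

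So (5) holds for small $\varepsilon$. ∎

## 4. An exact condition for the absence of radiation

From now on, constants again depend only on $\lambda$. In particular, they do not depend on $N$ or $\varepsilon$.

Let $\mathcal P$ be the linear span of the functions $J_m(kr)\cos m\theta$ and $J_m(kr)\sin m\theta$ with $m=0,N,2N,\dots$. Each $p\in\mathcal P$ solves $(\Delta+k^2)p=0$.

Fix a radial $\chi\in C_c^\infty(B_R)$ with $\chi=1$ near $\overline{B_{R_2}}$. For $\phi$ as in Proposition 6, put

$$\mathcal F(p)=Q_G(\phi,\chi pZ).$$

The mean of $p$ over $r=a$ is $J_0(ka)p(0)=0$. Hence (5) gives

$$|\mathcal F(p)|\le C\eta\|p\|_{C^1(\overline{B_{a+1}})}.\tag{13}$$

This bound has no term of order $\delta$, which is what allows the fixed point argument below to close.

**Lemma 7.** *Suppose that $\tau=0$ and*

$$\int_A\beta\,\nabla\phi_B\cdot\nabla p\,dy=\mathcal F(p)\qquad\text{for all }p\in\mathcal P.\tag{14}$$

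*Then $u$ is an exponentially decaying trapped mode in $\Omega_H$.*

*Proof.* For $r>R_2$, let $v=P\phi$. For $\psi\in H^1(\mathbb R^2)$ supported in $r>R_2$,

$$Q_G(\phi,\psi Z)=\int(\nabla v\cdot\nabla\psi-k^2v\psi)\,dy.\tag{15}$$

By (5), $(\Delta+k^2)v=0$ for $R_2<r<R$. Since $v\in H^1$ vanishes for $r>R$, it has zero trace on $r=R$. It is therefore smooth up to that circle from inside.

Let $g=\chi pZ$. Then $\partial_zg=\lambda g$ on the surface, and $\Delta g=Z(\Delta_y+k^2)(\chi p)$. On the bottom, $\partial_ng=0$ outside $A$. Over $A$, using $\beta=k^{-1}\sinh kb$,

$$\partial_ng\,dS=\big(-\cosh(kb)\nabla b\cdot\nabla p+k\sinh(kb)\,p\big)dy=-\operatorname{div}(\beta\nabla p)\,dy.$$

Green's formula in $\Omega_G$ gives

$$\mathcal F(p)=\int_A\beta\,\nabla\phi_B\cdot\nabla p-\int_{R_2<r<R}v\,(\Delta+k^2)(\chi p).$$

In the last integral we may replace $\chi p$ by $(\chi-1)p$. A second application of Green's formula shows that this integral equals $\int_{r=R}p\,\partial_rv\,ds$, with the derivative taken from inside.

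By (14), this boundary integral vanishes for all $p\in\mathcal P$. Since $v$ is symmetric and $J_m(kR)\neq0$, we get $\partial_rv=0$ on $r=R$. So $v$ solves the Helmholtz equation across that circle. By analyticity, $v=0$ for all $r>R_2$.

Every element of $H^1(\Omega_H)$ has the form $g_1+\psi Z$, with $g_1\in X_H$ and $\psi$ supported in $r>R_2$. We have $Q_H(u,g_1)=0$ because $\tau=0$. We have $Q_H(u,\psi Z)=0$ by (15), because $u$ is a multiple of $\phi$ outside $D$. Thus $u$ solves (1), and $u\ne0$ because $\ell(u)=N$.

For $r>R_2$ we have $u=\sum_{n\ge1}u_nZ_n$, with $u_n\in L^2$ and $\Delta u_n=\kappa_n^2u_n$. Hence $u$ decays exponentially. ∎

## 5. Proof of Theorem 1

On $A$, put $d=(r-R_1)(R_2-r)$ and $w=\exp(-1/d)$. Extend $w$ by zero. Let $\mathcal Y$ be the Hilbert space completion of $\mathcal P$ in the norm

$$\|p\|_*^2=\int_Aw\,|\partial_rp|^2dy.$$

**Lemma 8.** *For $p\in\mathcal P$ and every integer $s\ge0$,*

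$$\int_Aw(|\nabla p|^2+p^2)\le C\|p\|_*^2,\qquad \|p\|_{C^1(\overline{B_{a+1}})}\le C\|p\|_*,\qquad \|w\,\partial_rp\|_{C^s(\mathbb R^2)}\le C_s\|p\|_*.$$

*The constants are independent of $N$, and the estimates extend to $\mathcal Y$ by continuity.*

*Proof.* We first show that

$$\int_Aw(|\nabla p|^2+p^2)+\int_{B_{R_1}}p^2\le C\|p\|_*^2.\tag{16}$$

Both sides are diagonal in angular Fourier modes. So it suffices to treat one mode $m$, with a constant uniform over all integers $m\ge0$.

For large $m$, the power series of $J_m$ gives

$$r\,\partial_r\big(J_m(kr)\big)\ge\tfrac m2J_m(kr)>0\qquad\text{for }0<r\le R_2.$$

This bounds the first integral in (16). It also shows that $J_m(kr)$ increases in $r$, so the second integral is at most $C\int_Awp^2$.

For each of the finitely many remaining $m$, (16) holds because $J_m(kr)$ is not constant on $A$. This proves (16). The second estimate of the lemma follows by interior regularity.

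For the third estimate, let $y\in A$. The disc of radius $d(y)^2$ about $y$ lies in $A$. On this disc $1/d$ differs from $1/d(y)$ by at most $4/3$, since $|\nabla d|\le1$ and $d\le1/4$. So $w$ is comparable to $w(y)$ there. Interior estimates and (16) give

$$|\partial^\alpha p(y)|\le C_\alpha\, d^{-2|\alpha|-2}w^{-1/2}\|p\|_*.$$

Also $|\partial^\alpha w|\le C_\alpha d^{-2|\alpha|}w$. Hence

$$|\partial^\alpha(w\,\partial_rp)|\le C_\alpha\, d^{-2|\alpha|-4}w^{1/2}\|p\|_*.$$

The right side is bounded and tends to zero at $\partial A$. ∎

### Choice of parameters

Let $\beta$ have size $\delta\le\delta_0$, and let $\phi$ come from Proposition 6 with $\eta\le\delta$. Define a bilinear form on $\mathcal Y$ by

$$\mathcal B(q,p)=\int_Aw\,\partial_rq\;\nabla\phi_B\cdot\nabla p\,dy.$$

By Lemma 4(b), Lemma 8 and (3), this form is bounded and

$$\mathcal B(q,q)\ge(c_0-C\delta)\|q\|_*^2.$$

First fix $\delta$ so that $C\delta\le c_0/2$.

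By (13) and Lemma 8, $\mathcal F$ extends to $\mathcal Y$ with norm at most $C\eta$. The Lax–Milgram theorem gives a unique $q\in\mathcal Y$ with

$$\mathcal B(q,p)=\mathcal F(p)\qquad\text{for all }p\in\mathcal Y,\tag{17}$$

and $\|q\|_*\le C\eta$. By Lemma 8, $\|w\,\partial_rq\|_{C^4}\le C'\eta$.

Next fix $\eta\le\delta$ with $C'\eta\le\delta$. Finally fix $N$, and then $\varepsilon$, as in Proposition 6.

### The fixed point

Let $\mathcal K$ be the product of $T$ with the set of symmetric corrugations of size $\delta$. It is closed and convex in $\mathbb R\times C^3$. Define

$$\mathcal T(t,\beta)=\big(t-\tau/\mu_1,\ w\,\partial_rq\big).$$

By (12), the first component lies in $T$. The second is a symmetric corrugation with $C^4$ norm at most $\delta$. So $\mathcal T$ maps $\mathcal K$ into a compact subset of $\mathcal K$.

To check continuity, take a convergent sequence in $\mathcal K$. By Proposition 6, $\tau$ converges, $\phi_B$ converges in $L^2(A)$, and $\mathcal F(p)$ converges for each $p\in\mathcal P$, each to its value at the limit point.

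The $C^2$ bound of Lemma 4(b) upgrades the convergence of $\phi_B$ to $C^1(\overline A)$. Thus $\mathcal B$ converges in norm, and the uniformly bounded functionals $\mathcal F$ converge weakly. By (17) and uniform coercivity, $q$ converges weakly in $\mathcal Y$. The linear map $q\mapsto w\,\partial_rq$ is compact into $C^3$, so $w\,\partial_rq$ converges in $C^3$. Hence $\mathcal T$ is continuous.

Schauder's theorem gives a fixed point. There $\tau=0$ and $\beta=w\,\partial_rq$, so (17) becomes (14). By Lemma 8, $\beta$ is smooth. The depth $H$ in (7) is therefore smooth, positive, and equal to $1$ for $r\ge R_2$. Lemma 7 gives the trapped mode. ∎

**Remark.** Since $\delta$ and then $\varepsilon$ can be arbitrarily small, so can the $C^3$ norm of the corrugation and the total volume of the seamounts. The evanescent modes of deep water are essential. The shallow-water equation $-\operatorname{div}(H\nabla v)=\lambda v$ has no nonzero $L^2$ solution for such an $H$, by Rellich's lemma and unique continuation.

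## 6. Two dimensions: proofs of Theorems 2 and 3

The notation of this section is independent of Sections 2–5.

Conformal reduction to a weighted boundary condition goes back to Kreisel [1]. Using a monotone coefficient to show that a solution vanishing at one point is trivial follows an idea of Frank, Lenzmann and Silvestre [19]. The new observation is that, in half-plane coordinates, the weight is always monotone.

We use the standard fact that weak solutions of Robin problems with bounded coefficients on Lipschitz domains are locally bounded up to the boundary [20].

### The weight is decreasing

Let $\Omega$ be a channel or a container. Reflect it into the upper half-plane $\mathbb H$. By the Riemann and Carathéodory theorems, there is a conformal map $f:\mathbb H\to\Omega$ taking $(0,\infty)$ increasingly onto $S$. It takes $(-\infty,0)$ onto the rigid boundary.

The harmonic function $\operatorname{Im}f$ is bounded and positive, and it vanishes on $(0,\infty)$. Put $m(s)=\operatorname{Im}f(-s)\ge0$ for $s>0$. The Poisson formula and the Cauchy–Riemann equations give

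$$\rho(t):=f'(t)=\frac1\pi\int_0^\infty\frac{m(s)}{(t+s)^2}\,ds,\qquad t>0.\tag{18}$$

Since $m$ is bounded and not identically zero,

$$0<\rho(t)\le C/t,\qquad \rho'(t)<0.\tag{19}$$

Let $u$ be a bounded real solution of (1) with $\lambda>0$, and put $U=u\circ f$. By conformal invariance of the Dirichlet integral, $U$ is harmonic in $\mathbb H$. Its outward normal derivative is $0$ on $(-\infty,0)$ and equals

$$q(t)=\lambda\rho(t)U(t)\quad\text{on }(0,\infty).$$

In particular, $U$ is smooth up to $\mathbb R\setminus\{0\}$.

**Lemma 9.** *Suppose that $|q(t)|\le Ct^{\gamma-1}$ for all $t>0$, where $0<\gamma<1$. Then $U=U_0+V$, where $U_0$ is a constant and*

$$V(\zeta)=-\frac1\pi\int_0^\infty\log|1-\zeta/s|\;q(s)\,ds,\qquad |V(\zeta)|\le C|\zeta|^\gamma.$$

*Proof.* The bound follows by rescaling $s$ by $|\zeta|$. The function $V$ is harmonic and has the same Neumann data as $U$ on $\mathbb R\setminus\{0\}$. The even reflection of $U-V$ is therefore harmonic in $\mathbb C\setminus\{0\}$. It is bounded near $0$ and grows sublinearly, so it is constant. ∎

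**Lemma 10.** *If $|U(t)|\le Ct^\gamma$ for all $t>0$, where $\frac12<\gamma<1$, then $U\equiv0$.*

*Proof.* By (19), $|q(t)|\le C\min(t^{\gamma-1},t^{-1})$. So $q$, extended by zero, lies in $L^2(\mathbb R)$.

By Lemma 9, $U'=-\mathcal Hq$ on $(0,\infty)$, where $\mathcal H$ is the Hilbert transform. Since $\mathcal H$ is skew-adjoint on $L^2(\mathbb R)$,

$$\lambda\int_0^\infty\rho\,UU'\,dt=-\int_{\mathbb R}q\,\mathcal Hq\,dt=0.$$

We also have $\rho U^2\le C\min(t^{2\gamma-1},t^{-1})$, which tends to zero at both ends of $(0,\infty)$. Integration by parts gives

$$\int_0^\infty\rho'\,U^2\,dt=0.$$

Since $\rho'<0$, the function $U$ vanishes on $(0,\infty)$. Then $q=0$, and Lemma 9 gives $U\equiv0$. ∎

### Proof of Theorem 2

We may assume that $u$ is real and tends to zero as $x\to-\infty$. Separation of variables in the left half-strip gives $|u|\le C\exp(\kappa x)$. Here $\kappa$ is the first positive root of $\kappa\tan(\kappa d_-)=-\lambda$, so $\kappa d_->\pi/2$.

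Since $m(s)=d_-$ for small $s$, (18) gives $t\rho(t)\to d_-/\pi$ as $t\to0$. Hence $f(t)=(d_-/\pi+o(1))\log t$.

Choose $\gamma$ with $\frac12<\gamma<\min(1,\kappa d_-/\pi)$. Then $|U(t)|\le Ct^\gamma$ for small $t$, and hence for all $t>0$ because $U$ is bounded. Lemma 10 gives $u=0$.

By separation of variables, a trapped mode or a totally reflected wave is bounded and tends to zero at one end at least. So neither exists. ∎

### Proof of Theorem 3

For $\lambda=0$ the eigenfunctions are the constants. Let $\lambda>0$. We first show that, for some $\alpha>0$,

$$\rho(t)\le Ct^{\alpha-1}\qquad\text{for all }t>0.\tag{20}$$

Let $\mathcal A(r)$ be the area of $f(\mathbb H\cap B_r)$, and let $l(r)$ be the length of $f(\mathbb H\cap\partial B_r)$. For almost every small $r$, the relative isoperimetric inequality in $\Omega$ and Cauchy–Schwarz give

$$\mathcal A(r)\le Cl(r)^2\le C\pi r\,\mathcal A'(r).$$

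Hence $\mathcal A(r)\le Cr^{2\alpha}$ for some $\alpha>0$.

Extend $f$ by reflection across $(0,\infty)$. The mean value inequality for $|f'|^2$ on the disc $|\zeta-t|<t$ gives $\pi t^2\rho(t)^2\le2\mathcal A(2t)$. This proves (20) for small $t$, and (19) covers the remaining $t$. By (19) we may also decrease $\alpha$, so we take $\alpha=3/(4n)$ with $n\in\mathbb N$.

Since $U$ is bounded, $|q|\le Ct^{\alpha-1}$. By Lemma 9, $u$ has a limit $U_0$ at the left endpoint of $S$.

Suppose that $U_0=0$. Then $|U(t)|\le Ct^\alpha$. If $|U(t)|\le Ct^{j\alpha}$ with $j<n$, then (20) gives $|q|\le Ct^{(j+1)\alpha-1}$, and Lemma 9 gives $|U(t)|\le Ct^{(j+1)\alpha}$. By induction, $|U(t)|\le Ct^{3/4}$. Lemma 10 now gives $u=0$.

Thus the linear functional $u\mapsto U_0$ is injective on each eigenspace, so each eigenspace is one-dimensional. The statement for the right endpoint follows by reflecting $x$. ∎
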